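\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Id}{\operatorname{Id}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
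\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title{From plans to stripes: Ground states of competing nonlocal energies\\ and the vanishing regularization of optimal transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the ground states, in dimensions up to three, of a class of isotropic two-phase energies in which both the attraction and the repulsion are nonlocal. The class consists of the superpositions of Yukawa potentials in which the short ranges attract and the long ranges repel. It contains the fractional perimeter with Coulomb or Riesz repulsion, as well as the two-Yukawa potential. For all values of the parameters, every configuration that is neither constant nor made of equally spaced stripes has strictly higher energy than some stripe pattern. The proof rests on a monotonicity formula with respect to the range of the interaction. We apply this result to the nonlocal regularization of optimal transport, when the mass of a segment or of a square has to be split between two parallel copies of it. By means of a sharp comparison between the quadratic transport cost and the $H^{-1}$ norm in the plane, we compute the exact constant in the vanishing-regularization limit and prove that optimal maps split the mass along stripes of an explicit width.
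\end{abstract}

\section{Introduction}

In this paper we prove that the competition between a nonlocal attraction and a nonlocal repulsion produces periodic stripes, and we use this fact to describe how regularized transport maps approximate a transport plan that splits mass. The main idea is to compare a configuration with a stripe pattern at all interaction ranges at once. We show that the two energies, as functions of the range, cross at most once and always in the same direction.

Our starting point is the model of Carioni, Del Grande, Iglesias and Sch\"onberger \cite{CDIS26}. They add to the Kantorovich functional $\Fcal$ a singular nonlocal penalty of strength $\epsilon$, and show that the resulting functional $\Fcal_\epsilon$ is finite only on plans induced by maps. Let $Q=(0,1)^m$, let $\mu$ be the uniform probability measure on $Q\times\{0\}\subset\R^{m+1}$, and let $\nu$ be the uniform probability measure on $Q\times\{-1,1\}$. For the quadratic cost and the fractional kernel, the problem is to minimize
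\begin{equation}\label{eq:G}
\Gcal_\epsilon(T):=\int|x-T(x)|^2\dd\mu(x)+\epsilon\iint\frac{|T(x)-T(x')|^q}{|x-x'|^{m+s}}\dd\mu(x)\dd\mu(x')
\end{equation}
among maps with $T_\#\mu=\nu$, where $q>1$ and $s=\alpha q\in(0,1)$. For $\epsilon=0$ the optimal plan sends half of the mass at each point upwards and half downwards, which a map can only imitate by oscillating. For $m=1$ it is shown in \cite[Example~4.6]{CDIS26} that this costs an amount of order $\epsilon^{2/(2+s)}$. The scaling law leaves open which pattern the optimal maps form, and what the exact cost is.

This is a question about pattern formation. The penalty acts as a fractional perimeter on the set of points sent upwards, while the transport cost forces this set to mix finely with its complement. The standard model of such a competition assigns to $u:\R^m\to\{-1,1\}$ the energy per unit volume
\begin{equation}\label{eq:Eintro}
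\Ecal=\int_{\R^m}K(|k|)\dd S(k),
\end{equation}
where $S$ is the power spectrum of $u$. We consider symbols which, up to an additive constant, have the form
\begin{equation}\label{eq:Kintro}
K(|k|)=\int_{[0,\infty)}\frac{\dd\eta(\lambda)}{|k|^2+\lambda^2},\qquad \eta\geq0\ \text{on }[0,\lambda_*],\quad \eta\leq0\ \text{on }(\lambda_*,\infty).
\end{equation}
The symbol $|k|^s+\gamma|k|^{-2}$ of the fractional Ohta--Kawasaki energy is of this type. So are the symbols of a fractional perimeter with Riesz repulsion, of a difference of two fractional perimeters, and of the two-Yukawa potential.

Our main result, Theorem~\ref{thm:ground}, states that for $m\leq3$ every configuration that is neither constant nor made of equally spaced stripes has strictly higher energy \eqref{eq:Eintro} than some stripe pattern. The search for ground states is thereby reduced to minimizing an explicit function of the stripe width. No parameter is assumed to be small, and the competitors include all periodic functions and all stationary random fields. As consequences we obtain the full zero-temperature phase diagram of the symmetric two-Yukawa model (Example~\ref{ex:yukawa}) and a family of interpolation inequalities with optimal constants (Corollary~\ref{cor:moments}).

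The mechanism is the following. Let $Y(\lambda)$ be the Yukawa energy of a configuration, with symbol $(|k|^2+\lambda^2)^{-1}$, and let $Y_h(\lambda)$ be that of stripes of width $h$. We prove in Theorem~\ref{thm:monotone} that
\[
\lambda\mapsto\frac{Y(\lambda)-Y_h(\lambda)}{\partial_hY_h(\lambda)}
\]
is strictly decreasing, unless the configuration consists of these stripes. If $h$ is chosen so that the numerator vanishes at $\lambda_*$, then the stripes are at least as good for every repulsive component of \eqref{eq:Kintro}, and strictly better for every attractive one.

To return to \eqref{eq:G}, we have to compare the transport cost with a Coulomb energy. Linearization is not available, since the densities oscillate with amplitude of order one. In Proposition~\ref{prop:cost} we show that for $m\leq2$ the transport cost nevertheless dominates the squared $H^{-1}$ norm with constant one, which is optimal. This leads, in Theorem~\ref{thm:OT}, to
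\[
\min\Fcal_\epsilon-\min\Fcal=\Big(\frac{2+s}{12s}\,h_*^2+o(1)\Big)\,\epsilon^{\frac2{2+s}}\qquad\text{for }m\in\{1,2\},
\]
with an explicit $h_*=h_*(m,q,s)$. Moreover, around most points of $Q$, optimal maps send the mass alternately upwards and downwards along stripes of width $h_*\epsilon^{1/(2+s)}$, up to an error that vanishes with $\epsilon$.

\textbf{Related works.}
Vanishing gradient penalizations of the Monge problem were studied in \cite{DLS16}. For the nonlocal penalization, the scaling law of \cite{CDIS26} is the only previous result on mass splitting that we know of.

Rigorous results on stripes have mostly concerned a local attraction. In one dimension, periodicity was proved in \cite{Mul93,RW03} and, by reflection positivity, in \cite{GLL09}. In higher dimensions, the uniform distribution of the Ohta--Kawasaki energy was established in \cite{ACO09}, and interpolation inequalities with nonoptimal constants can be found in \cite{CO16}. Stripes were shown to be optimal in thin domains \cite{MS14}, and near a critical value of the coupling for anisotropic \cite{GS16,DR19} and isotropic \cite{DR24} models. The closest work is the recent paper of Reggiani \cite{Reg26}, which proves the global minimality of lamellae for the classical perimeter with Coulomb or Yukawa repulsion.

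When the attraction is nonlocal as well, the interaction is a difference of reflection positive kernels and reflection arguments no longer apply directly; see \cite{BEGM13} for a one-dimensional analysis at widely separated scales. Fractional perimeters with a repulsive term were studied in \cite{FFMMM15,DNRV15,DNV17}, mainly in regimes where balls are optimal, and the two-Yukawa potential is a common model for microphase separation \cite{AW07}. To our knowledge, the periodicity of the ground states of these energies is new even for $m=1$.

Several of our tools come from elsewhere. Splitting a kernel into a part with nonnegative Fourier transform and a part controlled in real space is the linear programming method of \cite{CE03,CK07}. The splitting \eqref{eq:split} amounts to the extremal band-limited minorant of the Poisson kernel, see \cite{CCM19}. The triangle inequality \eqref{eq:triangle} is classical in the theory of random sets \cite{Mat93}. The description of microstructures by translation-invariant measures follows \cite{AM01}. Comparisons between $W_2$ and $H^{-1}$ with constants depending on density bounds are given in \cite{Loe06,Pey18}, and the case $m=1$ of Proposition~\ref{prop:cost} is contained in \cite[Example~4.6]{CDIS26}.

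\textbf{Structure of the paper.}
Section~\ref{sec:monotone} contains the monotonicity formula. In Section~\ref{sec:ground} we deduce the characterization of ground states and discuss examples. Section~\ref{sec:cost} compares the transport cost with the $H^{-1}$ norm, and Section~\ref{sec:OT} treats the limit $\epsilon\to0$ in \eqref{eq:G}.

\textbf{Notation.}
We write $Q=(0,1)^m$, $B_r(x)$ for the open ball of radius $r$ about $x$, and $B_r=B_r(0)$. The Fourier transform is $\hat\varphi(k)=\int e^{-ik\cdot x}\varphi(x)\dd x$, and $\zeta$ is the Riemann zeta function. We use the conventions $1/0=+\infty$ and $\sin(t)/t=1$ at $t=0$. The set of Borel maps pushing $\mu$ forward to $\nu$ is denoted by $\Tcal(\mu,\nu)$.

\section{A monotonicity formula for Yukawa energies}\label{sec:monotone}

In this section we compare an arbitrary configuration with stripes. After fixing the setting, we prove an inequality for subadditive functions (Lemma~\ref{le:subadditive}) and a rigidity statement (Lemma~\ref{le:rigidity}), which together yield Theorem~\ref{thm:monotone}.

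Let $\Xcal$ be the Polish space of measurable functions $u:\R^m\to\{-1,1\}$ with the topology of $L^1_{\rm loc}$. A \emph{state} is a translation-invariant Borel probability measure $P$ on $\Xcal$, and $\E$ denotes the expectation with respect to $P$. The correlation function
\[
C_P(z):=\E\int_Qu(x)u(x+z)\dd x
\]
is continuous and positive definite, with $C_P(0)=1$. By Bochner's theorem, $C_P(z)=\int\cos(k\cdot z)\dd S_P(k)$ for a unique symmetric probability measure $S_P$ on $\R^m$. For every Schwartz function $\varphi$ and every $x\in\R^m$ one has
\begin{equation}\label{eq:plancherel}
\E\,|\varphi*u(x)|^2=\int|\hat\varphi|^2\dd S_P.
\end{equation}
Since $u$ takes the values $\pm1$, it holds that $1-C_P(z)=\E\int_Q|u(x+z)-u(x)|\dd x$, and therefore
\begin{equation}\label{eq:triangle}
1-C_P(z+z')\leq\big(1-C_P(z)\big)+\big(1-C_P(z')\big).
\end{equation}
The \emph{Yukawa energy} of $P$ is
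\[
Y_P(\lambda):=\int\frac{\dd S_P(k)}{|k|^2+\lambda^2}\qquad\text{for }\lambda\geq0,
\]
and it can be infinite only for $\lambda=0$.

A function $u\in\Xcal$ that is periodic with respect to some lattice defines a state, namely the law of a uniformly distributed translate of $u$. In this case $S_P=\sum_k|u_k|^2\delta_k$, where $u_k$ are the Fourier coefficients of $u$. If $u$ has mean zero, then $Y_P(0)$ is the mean value of $|\nabla v|^2$, where $v$ is a periodic solution of $-\Delta v=u$.

We call a state \emph{constant} if it is concentrated on the two constant functions, which is equivalent to $S_P=\delta_0$. For $h>0$ we call it \emph{$h$-striped} if it is concentrated on
\[
\Scal_h:=\big\{x\mapsto\sgn\sin\big(\pi(x\cdot\theta-t)/h\big)\,:\,\theta\in\mathbb S^{m-1},\ t\in\R\big\},
\]
and \emph{striped} if this holds for some $h$. By translation invariance, the integral over $Q$ in the definition of $C_P$ can be replaced by the average over an arbitrarily large cube. For an $h$-striped state this gives $C_P(z)=\E\,c_h(z\cdot\theta)$, where
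\begin{equation}\label{eq:squarewave}
c_h(t)=\sum_{n\geq1\text{ odd}}\frac{8}{\pi^2n^2}\cos\frac{n\pi t}{h},\qquad\text{and}\qquad c_h(t)=1-\frac{2|t|}{h}\quad\text{for }|t|\leq h.
\end{equation}
Thus $S_P$ gives mass $8/(\pi n)^2$ to the sphere $|k|=n\pi/h$ for each odd $n\geq1$, and $Y_P$ equals
\begin{equation}\label{eq:Yh}
Y_h(\lambda):=\frac1{\lambda^2}\Big(1-\frac{\tanh(\lambda h/2)}{\lambda h/2}\Big),\qquad Y_h(0):=\frac{h^2}{12}.
\end{equation}

A function $g$ on $[0,h]$ is \emph{subadditive} if $g(t)\leq g(r)+g(t-r)$ for $0\leq r\leq t\leq h$, and \emph{additive} if equality always holds. Subadditivity does not imply that $g(r)/r$ is nonincreasing. The next lemma provides a class of weights against which it behaves as if it were.

\begin{lemma}\label{le:subadditive}
Let $\beta\in C^2([0,h])$ satisfy $\int_0^hr^2\beta(r)\dd r=0$, and suppose that there is $r_0\in(0,h)$ such that $\beta''>0$ on $(0,r_0)$ and $\beta<0$ on $(r_0,h]$. Then every continuous subadditive function $g:[0,h]\to[0,\infty)$ satisfies
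\[
\int_0^hr\beta(r)g(r)\dd r\geq0,
\]
and equality holds only if $g$ is additive.
\end{lemma}

\begin{proof}
For $r\in(0,h]$ we define
\[
f(r):=\frac{12}{7}\Big(r^{-3}\int_0^rt^2\beta(t)\dd t+r^4\int_r^ht^{-5}\beta(t)\dd t\Big),\qquad p(r):=f(r)-\beta(r).
\]
Differentiation gives $f''=12p/r^2$, and the moment condition on $\beta$ gives $f(h)=f'(h)=0$. As $r\to0$ we have $f(r)\to\frac{12}{7}(\frac13+\frac14)\beta(0)=\beta(0)$, so $p$ extends continuously by $p(0)=0$.

We claim that $p>0$ on $(0,h]$. By the moment condition,
\[
f(r)=\frac{12}{7}\int_r^h\frac{r^7-t^7}{r^3t^5}\,\beta(t)\dd t>0\qquad\text{for }r_0\leq r<h.
\]
Hence $p>0$ on $[r_0,h]$. If $p$ were nonpositive somewhere in $(0,r_0)$, it would attain a nonpositive minimum in this open interval. At such a point $p''=12p/r^2-\beta''<0$, which is impossible. This proves the claim.

By Taylor's formula, $f(r)=12\int_r^h(t-r)t^{-2}p(t)\dd t$. Using $\beta=f-p$, Tonelli's theorem and $\int_0^tr(t-r)\dd r=t^3/6$, we find
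\begin{align*}
\int_0^hr\beta(r)g(r)\dd r&=\int_0^hp(t)\Big(\frac{12}{t^2}\int_0^tr(t-r)g(r)\dd r-t\,g(t)\Big)\dd t\\
&=6\int_0^h\frac{p(t)}{t^2}\int_0^tr(t-r)\big(g(r)+g(t-r)-g(t)\big)\dd r\dd t.
\end{align*}
Both assertions follow, since $p>0$ and the last bracket is continuous and nonnegative.
\end{proof}

The second lemma will identify the case of equality.

\begin{lemma}\label{le:rigidity}
Let $P$ be a state on $\R^3$ such that $r\mapsto1-C_P(r\theta)$ is additive on $[0,h]$ for every $\theta\in\mathbb S^2$, and such that $\cos(h|k|)=-1$ for $S_P$-a.e.~$k$. Then $P$ is $h$-striped.
\end{lemma}

\begin{proof}
\textit{Step 1: The interfaces are parallel planes.} For $|z|\leq h$ and $t\in[0,1]$, the nonnegative function
\[
x\mapsto|u(x+tz)-u(x)|+|u(x+z)-u(x+tz)|-|u(x+z)-u(x)|
\]
has zero expected integral over every unit cube. Hence, for $P$-a.e.~$u$, it vanishes almost everywhere for a countable dense set of pairs $(z,t)$, and then for all pairs by the continuity of translations in $L^1_{\rm loc}$. We fix such a $u$ and denote by $A_\pm$ the set of points at which $\{u=\pm1\}$ has density one.

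Let $x,x+z\in A_+$ with $|z|\leq h$. The set of $w$ with $u(x+w)=u(x+z+w)=1$ has density one at the origin, and $u(x+tz+w)=1$ for almost every such $w$. Thus $x+tz\in A_+$, and the same argument applies to $A_-$. If $B$ is an open ball of diameter $h$, then $A_+\cap B$ and $A_-\cap B$ are therefore disjoint convex sets that cover $B$ up to a null set. By the separation theorem, $u$ is either constant in $B$ or equal there to the sign of an affine function.

In particular, for each $x\in\supp Du$ there is a plane $H_x\ni x$ that coincides with $\supp Du$ in $B_{h/2}(x)$. For $x'\in H_x\cap B_{h/2}(x)$ we must have $H_{x'}=H_x$, and by iteration $H_x\subset\supp Du$. Two different planes of this family cannot meet the same open ball of diameter $h$, so they are parallel and at distance at least $h$. We conclude that $u(x)=f(x\cdot\theta)$ for some $\theta\in\mathbb S^2$ and a piecewise constant function $f$ whose jumps are at least $h$ apart.

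\textit{Step 2: The planes are equally spaced.} Let $\varphi$ be the Schwartz function with $\hat\varphi(k)=\cos(h|k|/2)e^{-|k|^2}$. By \eqref{eq:plancherel} and the assumption on $S_P$, we have $\varphi*u=0$ for $P$-a.e.~$u$. For $u=f(x\cdot\theta)$ this says that the convolution of $f(\cdot+h/2)+f(\cdot-h/2)$ with a Gaussian vanishes, whence $f(\cdot+h)=-f$. So $f$ jumps at some point $t_0$, and then at all points of $t_0+h\Z$. By Step~1 it has no other jumps, that is, $u\in\Scal_h$.
\end{proof}

We can now state the main result of this section. For fixed $h>0$ we set
\[
Z(\lambda):=\int_0^hr^2\cosh\big(\lambda(h-r)\big)\dd r,
\]
which is positive and increasing on $[0,\infty)$. A direct computation gives $Z(\lambda)=h^2(1+\cosh\lambda h)\,\partial_hY_h(\lambda)$, so the function below is a constant multiple of the quotient in the introduction.

\begin{thm}[Monotonicity formula]\label{thm:monotone}
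Let $m\leq3$ and $h>0$, and let $P$ be a state on $\R^m$ that is not $h$-striped. Then
\[
\Xi(\lambda):=\frac{1+\cosh\lambda h}{Z(\lambda)}\big(Y_P(\lambda)-Y_h(\lambda)\big)
\]
is strictly decreasing on $[0,\infty)$, where the value $\Xi(0)=+\infty$ is allowed.
\end{thm}

\begin{proof}
A function on $\R^m$ can be regarded as a function on $\R^3$ that does not depend on the last $3-m$ variables. This changes neither $Y_P$ nor the property of being $h$-striped, so we may assume that $m=3$.

\textit{Step 1: Splitting the Yukawa symbol.} We introduce the spherical average
\begin{equation}\label{eq:g}
g(r):=\frac1{4\pi}\int_{\mathbb S^2}\big(1-C_P(r\theta)\big)\dd\theta=1-\int\frac{\sin r|k|}{r|k|}\dd S_P(k),
\end{equation}
which is continuous, nonnegative and, by \eqref{eq:triangle}, subadditive. An elementary integration shows that
\begin{equation}\label{eq:split}
\frac{1+\cosh\lambda h}{|k|^2+\lambda^2}=\frac{1+\cos h|k|}{|k|^2+\lambda^2}+\int_0^hr\cosh\big(\lambda(h-r)\big)\frac{\sin r|k|}{r|k|}\dd r.
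\end{equation}
Integrating with respect to $S_P$, we obtain
\[
(1+\cosh\lambda h)\,Y_P(\lambda)=\int\frac{1+\cos h|k|}{|k|^2+\lambda^2}\dd S_P(k)+\int_0^hr\cosh\big(\lambda(h-r)\big)\big(1-g(r)\big)\dd r.
\]
The same identity holds for an $h$-striped state. In that case \eqref{eq:squarewave} shows that the first integral vanishes and that the spherical average equals $r/h$ on $[0,h]$. Subtracting the two identities yields
\begin{equation}\label{eq:Xi}
\Xi(\lambda)=\frac1h+\int\frac{1+\cos h|k|}{Z(\lambda)(|k|^2+\lambda^2)}\dd S_P(k)-\int_0^hr\,w_\lambda(r)g(r)\dd r,\qquad w_\lambda(r):=\frac{\cosh(\lambda(h-r))}{Z(\lambda)}.
\end{equation}

\textit{Step 2: Both terms are monotone.} Fix $0\leq\lambda_0<\lambda_1$. The first integral in \eqref{eq:Xi} is finite at $\lambda_1$. Since $Z$ is increasing, its value at $\lambda_0$ is at least as large, and the two values agree only if $\cos h|k|=-1$ for $S_P$-a.e.~$k$.

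For the second integral we set $\beta:=w_{\lambda_1}-w_{\lambda_0}$, so that $\int_0^hr^2\beta\dd r=0$ by the definition of $Z$. The quotient $\cosh(\lambda_1t)/\cosh(\lambda_0t)$ is strictly increasing in $t\geq0$. Hence there is $r_0\in(0,h)$ with $\beta>0$ on $[0,r_0)$ and $\beta<0$ on $(r_0,h]$. On $(0,r_0)$ we have $w_{\lambda_1}>w_{\lambda_0}>0$, and thus
\[
\beta''=\lambda_1^2w_{\lambda_1}-\lambda_0^2w_{\lambda_0}>0.
\]
By Lemma~\ref{le:subadditive}, $\int_0^hr\beta g\dd r\geq0$, with equality only if $g$ is additive on $[0,h]$. Altogether, $\Xi(\lambda_0)\geq\Xi(\lambda_1)$.

\textit{Step 3: Strictness.} Suppose that $\Xi(\lambda_0)=\Xi(\lambda_1)$. Then $\cos h|k|=-1$ for $S_P$-a.e.~$k$, and $g$ is additive on $[0,h]$. Since $g$ is the average of the subadditive functions $r\mapsto1-C_P(r\theta)$, which depend continuously on $\theta$, each of them is additive on $[0,h]$. Lemma~\ref{le:rigidity} shows that $P$ is $h$-striped, contrary to our assumption.
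\end{proof}

\begin{rem}
The restriction $m\leq3$ enters through \eqref{eq:g}, where the function $\sin(r|k|)/(r|k|)$ appearing in \eqref{eq:split} is recognized as the symbol of a spherical mean. We do not know whether Theorem~\ref{thm:monotone} holds for $m\geq4$.
\end{rem}

\section{Ground states of competing nonlocal energies}\label{sec:ground}

In this section we superpose Yukawa energies with weights that change sign once, and characterize the minimizing states. We then specialize to the two-Yukawa potential and to power laws.

Let $\lambda_*\geq0$, and let $\eta_+,\eta_-$ be nonzero nonnegative Borel measures such that
\begin{equation}\label{eq:H}
\eta_+\text{ is concentrated on }[0,\lambda_*],\qquad\eta_-\text{ is concentrated on }(\lambda_*,\infty),\qquad\int\frac{\dd(\eta_++\eta_-)}{(1+\lambda)^3}<+\infty.
\end{equation}
They describe the repulsion and the attraction, respectively. With $\eta:=\eta_+-\eta_-$ we define
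\begin{equation}\label{eq:K}
K(r):=\int\Big(\frac1{r^2+\lambda^2}-\frac1{1+\lambda^2}\Big)\dd\eta(\lambda),\qquad\Ecal(P):=\int K(|k|)\dd S_P(k).
\end{equation}
The term $1/(1+\lambda^2)$ only serves to make the integral converge. Since $S_P$ is a probability measure, additive constants in $K$ play no role, and we drop them in the examples.

If $\lambda_*>0$, the formula defines $K(r)\in(-\infty,+\infty]$ for all $r\geq0$. If $\lambda_*=0$, dominated convergence gives $r^2K(r)\to\eta_+(\{0\})>0$ as $r\to0$, and we set $K(0):=+\infty$. In both cases $K$ is bounded from below, so that $\Ecal$ is well defined, and $\Ecal(P)<+\infty$ implies $Y_P(\lambda_*)<+\infty$. We denote by $e(h)$ the common energy of the $h$-striped states.

\begin{thm}[Optimality of stripes]\label{thm:ground}
Let $m\leq3$ and assume \eqref{eq:H}. Then $e$ is finite, and the following holds:
\begin{itemize}
\item[(i)] If a state $P$ is neither constant nor striped, then $\Ecal(P)>e(h)$ for some $h>0$.
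\item[(ii)] The infimum of $\Ecal$ over all states equals $\inf_{h>0}e(h)$.
\item[(iii)] The function $e$ has at most one minimum point. If it has one, say $h_*$, then the minimizers of $\Ecal$ are exactly the $h_*$-striped states.
\end{itemize}
\end{thm}

\begin{proof}
Let $P$ be a state with $Y_P(\lambda_*)<+\infty$. At $r=|k|$, the bracket in \eqref{eq:K} is at least $-1$ and at most $(|k|^2+\lambda^2)^{-1}(1+\lambda^2)^{-1}$. The lower bound is integrable with respect to $S_P\otimes\eta_+$. The upper bound is integrable with respect to $S_P\otimes\eta_-$, because $Y_P(\lambda)\leq\min\{Y_P(\lambda_*),\lambda^{-2}\}$ for $\lambda>\lambda_*$. We may therefore exchange the integrals and find
\begin{equation}\label{eq:EY}
\Ecal(P)=\int\Big(Y_P(\lambda)-\frac1{1+\lambda^2}\Big)\dd\eta(\lambda).
\end{equation}
For a striped state the integrand is $O((1+\lambda)^{-3})$ by \eqref{eq:Yh}, so $e$ is finite.

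\textit{Part (i).} We may assume that $\Ecal(P)<+\infty$. As $P$ is not constant, we have $0<Y_P(\lambda_*)<\lambda_*^{-2}$. By \eqref{eq:Yh}, the map $h\mapsto Y_h(\lambda_*)$ is a bijection from $(0,\infty)$ onto $(0,\lambda_*^{-2})$, so we can choose $h$ with $Y_h(\lambda_*)=Y_P(\lambda_*)$. Then $\Xi(\lambda_*)=0$, and Theorem~\ref{thm:monotone} gives
\[
Y_P\geq Y_h\quad\text{on }[0,\lambda_*]\qquad\text{and}\qquad Y_P<Y_h\quad\text{on }(\lambda_*,\infty).
\]
Since $\eta_-\neq0$, we conclude from \eqref{eq:EY} that
\[
\Ecal(P)-e(h)=\int(Y_P-Y_h)\dd\eta_++\int(Y_h-Y_P)\dd\eta_->0.
\]

\textit{Part (ii).} By (i), only the constant states remain to be considered, and their energy is $K(0)$. If $\lambda_*=0$, this is infinite. If $\lambda_*>0$, we use that $Y_h(\lambda)$ increases to $\lambda^{-2}$ as $h\to\infty$. Monotone convergence, applied separately to $\eta_+$ and $\eta_-$, gives $e(h)\to K(0)$.

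\textit{Part (iii).} Let $h_*$ minimize $e$ and let $P_*$ be $h_*$-striped. By (ii), $P_*$ minimizes $\Ecal$. If $P$ is any minimizer, then so is $\frac12(P+P_*)$, since $\Ecal$ is affine. This state is not constant, so it is striped by (i). The sets $\Scal_h$ are pairwise disjoint, hence it is $h_*$-striped, and so is $P$. In particular, $h_*$ is unique.
\end{proof}

\begin{rem}
In the situation of (iii), every function $u\in\Xcal$ that is periodic with respect to some lattice satisfies $\sum_kK(|k|)|u_k|^2\geq e(h_*)$, with equality if and only if $u\in\Scal_{h_*}$. Thus stripes of width $h_*$ are the only minimizers on any flat torus into which they fit.
\end{rem}

\begin{example}[Two-Yukawa potential]\label{ex:yukawa}
Let $0<\lambda_0<\lambda_1$, $\gamma>0$ and $\eta=\gamma\delta_{\lambda_0}-\delta_{\lambda_1}$, so that
\[
K(r)=\frac{\gamma}{r^2+\lambda_0^2}-\frac1{r^2+\lambda_1^2}.
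\]
In $\R^3$ this is the symbol of the pair potential $(\gamma e^{-\lambda_0|x|}-e^{-\lambda_1|x|})/(4\pi|x|)$. By \eqref{eq:Yh},
\[
e(h)=K(0)+\frac2h\Big(\frac{\tanh(\lambda_1h/2)}{\lambda_1^3}-\gamma\,\frac{\tanh(\lambda_0h/2)}{\lambda_0^3}\Big),\qquad e(h)=\frac{\gamma-1}{12}h^2+O(h^4)\quad\text{as }h\to0.
\]
Theorem~\ref{thm:ground} now yields the complete phase diagram for $m\leq3$.

a) If $\gamma\leq(\lambda_0/\lambda_1)^3$, then $e>K(0)$, and the minimizers are the constant states.

b) If $(\lambda_0/\lambda_1)^3<\gamma<1$, then $e$ takes values below its limit at $0$ and below its limit at $\infty$. It therefore has a minimum point $h_*$, and the minimizers are the $h_*$-striped states.

c) If $\gamma\geq1$, then $K>0$ while $e(h)\to0$ as $h\to0$, so there is no minimizer.
\end{example}

\begin{example}[Power laws]\label{ex:power}
For $-2\leq a<b<1$ with $ab\neq0$ and $\gamma>0$, consider
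\begin{equation}\label{eq:power}
K(r)=\frac{r^b}{b}-\gamma\,\frac{r^a}{a}.
\end{equation}
For $p\in(-2,1)\setminus\{0\}$ there is $d_p>0$ such that
\[
\frac{r^p-1}{p}=-d_p\int_0^\infty\Big(\frac1{r^2+\lambda^2}-\frac1{1+\lambda^2}\Big)\lambda^{p+1}\dd\lambda,
\]
as one sees by differentiating in $r$ and rescaling $\lambda$. Hence \eqref{eq:power} corresponds to $\eta=(\gamma d_a\lambda^{a+1}-d_b\lambda^{b+1})\dd\lambda$ if $a>-2$, and to $\eta=\frac\gamma2\delta_0-d_b\lambda^{b+1}\dd\lambda$ if $a=-2$. In both cases \eqref{eq:H} holds. Let us write
\[
M_p(P):=\int|k|^p\dd S_P(k),\qquad\kappa_p:=\frac8{\pi^2}\big(1-2^{p-2}\big)\zeta(2-p).
\]
By \eqref{eq:squarewave}, an $h$-striped state has $M_p=\kappa_p(\pi/h)^p$. It follows that $e$ has the minimum point $h_*$ determined by
\begin{equation}\label{eq:hpower}
\kappa_b(\pi/h_*)^b=\gamma\,\kappa_a(\pi/h_*)^a.
\end{equation}
For $m\leq3$, the ground states are therefore the $h_*$-striped states, whatever the value of $\gamma$.

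For $s\in(0,1)$, the moment $M_s$ is a multiple of the fractional perimeter per unit volume. Indeed, by Tonelli's theorem,
\begin{equation}\label{eq:pers}
\int_{\R^m}\frac{1-C_P(z)}{|z|^{m+s}}\dd z=A_{m,s}M_s(P),\qquad A_{m,s}:=\int_{\R^m}\frac{1-\cos z_1}{|z|^{m+s}}\dd z=\frac{\pi^{m/2}\,|\Gamma(-s/2)|}{2^s\,\Gamma((m+s)/2)}.
\end{equation}
Thus, for $b=s$, the symbol \eqref{eq:power} describes the fractional Ohta--Kawasaki energy if $a=-2$, a fractional perimeter with Riesz repulsion if $-2<a<0$, and a difference of fractional perimeters if $a>0$.
\end{example}

Jensen's inequality shows that $M_p^{1/p}$ is nondecreasing in $p$ for any probability measure. For spectra of two-valued functions, the last example gives the optimal improvement of this fact.

\begin{cor}[Sharp interpolation inequalities]\label{cor:moments}
Let $m\leq3$ and $-2\leq a<b<1$ with $ab\neq0$. If $P$ is a nonconstant state for which $M_a(P)$ and $M_b(P)$ are finite, then
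\[
\Big(\frac{M_a(P)}{\kappa_a}\Big)^{1/a}\leq\Big(\frac{M_b(P)}{\kappa_b}\Big)^{1/b},
\]
with equality if and only if $P$ is striped.
\end{cor}

\begin{proof}
Define $h_*$ by $M_a(P)=\kappa_a(\pi/h_*)^a$, and then $\gamma$ by \eqref{eq:hpower}. For the symbol \eqref{eq:power}, the inequality $\Ecal(P)\geq e(h_*)$ reads $M_b(P)/b\geq\kappa_b(\pi/h_*)^b/b$. This is the assertion for either sign of $b$. The case of equality follows from Theorem~\ref{thm:ground}~(iii).
\end{proof}

\section{A sharp lower bound for the transport cost}\label{sec:cost}

In this section we show that the cost of splitting mass dominates a Coulomb energy. From now on $m\in\{1,2\}$, and $\mu,\nu$ are the uniform probability measures on $Q\times\{0\}$ and $Q\times\{-1,1\}$. We identify $Q\times\{0\}$ with $Q$ and write a map $T\in\Tcal(\mu,\nu)$ as $T=(X,u)$, with $X:Q\to Q$ and $u:Q\to\{-1,1\}$. Then $u$ has mean zero, and the transport cost of $T$ is $1+\int_Q|X(x)-x|^2\dd x$. We always extend $u$ to $\R^m$ so that it is even and $2$-periodic in each variable.

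The proof uses Kantorovich duality, with potentials built from the Coulomb potential of $u$. For a bounded continuous function $v$ we set
\[
v^\sharp(y):=\max_x\Big(v(x)-\frac12|x-y|^2\Big).
\]
A bound on $\Delta v$ does not make the function in brackets concave, so it may have many critical points. In the plane they can be controlled by a topological argument.

\begin{lemma}\label{le:hopflax}
Let $\T:=\R^2/2\Z^2$, and let $v\in C^\infty(\T)$ satisfy $|\Delta v|<2$. Then
\[
\int_\T\big(v^\sharp+(-v)^\sharp\big)\dd y\leq\int_\T|\nabla v|^2\dd x.
\]
\end{lemma}

\begin{proof}
\textit{Step 1: A signed sum over critical points.} We regard $v$ as a periodic function on $\R^2$ and set $\Phi(x):=x-\nabla v(x)$. By Sard's theorem, almost every $y$ is a regular value of $\Phi$. For such $y$, the function $F(x):=v(x)-\frac12|x-y|^2$ satisfies $-\nabla F=\Phi-y$. Its critical points form the finite set $\Phi^{-1}(y)$ and are nondegenerate. Writing $\iota(x):=\sgn\det D\Phi(x)$, we claim that
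\begin{equation}\label{eq:morse}
v^\sharp(y)=\max F\leq\sum_{x\in\Phi^{-1}(y)}\iota(x)F(x).
\end{equation}
Let $t<\max F$ be a regular value of $F$. Then $\{F\geq t\}$ is a nonempty compact planar surface with smooth boundary, along which $-\nabla F$ points outwards. By the Poincar\'e--Hopf theorem \cite[\S6]{Mil65}, its Euler characteristic is
\[
\chi(t)=\sum_{x\in\Phi^{-1}(y),\ F(x)>t}\iota(x).
\]
On the other hand, $\chi(t)$ is the number of components of $\{F\geq t\}$ minus the number of bounded components of $\{F<t\}$. A bounded component of $\{F<t\}$ would contain a local minimum of $F$, which is excluded by $\Delta F=\Delta v-2<0$. Hence $\chi(t)\geq1$. Moreover, $\sum_{x\in\Phi^{-1}(y)}\iota(x)$ is the degree of $\Phi$, which equals one because $\Phi-\Id$ is bounded. For $t_0$ below all critical values of $F$, we deduce that
\[
\max F-t_0\leq\int_{t_0}^{\max F}\chi(t)\dd t=\sum_{x\in\Phi^{-1}(y)}\iota(x)\big(F(x)-t_0\big)=\sum_{x\in\Phi^{-1}(y)}\iota(x)F(x)-t_0,
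\]
which is \eqref{eq:morse}.

\textit{Step 2: Integration.} For $x\in\Phi^{-1}(y)$ we have $F(x)=v(x)-\frac12|\nabla v(x)|^2$. The map $\Phi$ commutes with the translations by $2\Z^2$ and so descends to $\T$. Hence \eqref{eq:morse} and the area formula give
\[
\int_\T v^\sharp\dd y\leq\int_\T\Big(v-\frac12|\nabla v|^2\Big)\det D\Phi\dd x=\int_\T\Big(v-\frac12|\nabla v|^2\Big)\big(1-\Delta v+\det D^2v\big)\dd x.
\]
Adding the same inequality for $-v$, we arrive at
\[
\int_\T\big(v^\sharp+(-v)^\sharp\big)\dd y\leq\int_\T\big(-2v\Delta v-|\nabla v|^2\big)\dd x-\int_\T|\nabla v|^2\det D^2v\dd x.
\]
The first integral on the right equals $\int_\T|\nabla v|^2\dd x$. The second vanishes by Stokes' theorem, since its integrand is the pullback under $\nabla v:\T\to\R^2$ of the exact form $|p|^2\dd p_1\wedge\mathrm dp_2$.
\end{proof}

\begin{prop}\label{prop:cost}
Let $m\in\{1,2\}$ and $T=(X,u)\in\Tcal(\mu,\nu)$, and let $v$ be the periodic solution of $-\Delta v=u$ with mean zero. Then
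\[
\int_Q|X(x)-x|^2\dd x\geq\int_Q|\nabla v|^2\dd x.
\]
\end{prop}

\begin{proof}
Let $v_\delta$ be the convolution of $v$ with a nonnegative radial mollifier. It is smooth, even and $2$-periodic in each variable, and $|\Delta v_\delta|\leq1$. The functions $(\pm v_\delta)^\sharp$ have the same symmetries. Hence the conclusion of Lemma~\ref{le:hopflax} holds for $v_\delta$ with $Q$ in place of $\T$; for $m=1$ we apply the lemma to a function independent of $x_2$. On the set $\{u=\pm1\}$ we have
\[
u(x)v_\delta(x)-\frac12|X(x)-x|^2\leq(\pm v_\delta)^\sharp(X(x)).
\]
Integrating over $Q$ and using $T_\#\mu=\nu$, we obtain
\[
\int_Quv_\delta\dd x-\frac12\int_Q|X(x)-x|^2\dd x\leq\frac12\int_Q\big(v_\delta^\sharp+(-v_\delta)^\sharp\big)\dd y\leq\frac12\int_Q|\nabla v_\delta|^2\dd x.
\]
The claim follows by letting $\delta\to0$, since $\int_Quv\dd x=\int_Q|\nabla v|^2\dd x$.
\end{proof}

The constant is optimal, as equality holds for the maps in Step~1 of the next proof.

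\section{Sharp asymptotics for vanishing regularization}\label{sec:OT}

In this section we combine Theorem~\ref{thm:ground} and Proposition~\ref{prop:cost} to find the exact cost of mass splitting and the pattern that realizes it. We recall from \cite[Propositions~2.1 and~2.3]{CDIS26} that the regularized Kantorovich functional $\Fcal_\epsilon$ equals $\Gcal_\epsilon(T)$ on the plan induced by a map $T$ and is infinite on all other plans, and that its minimum is attained once it is not identically infinite. Since $\min\Fcal=1$, we have $\min\Fcal_\epsilon-\min\Fcal=\min\Gcal_\epsilon-1$. With the constants of Example~\ref{ex:power}, we set
\[
B:=\pi^s\kappa_sA_{m,s},\qquad h_*:=\big(3\cdot2^qsB\big)^{\frac1{2+s}},\qquad\ell=\ell_\epsilon:=\epsilon^{\frac1{2+s}}.
\]
By \eqref{eq:pers}, the fractional perimeter $A_{m,s}M_s$ of an $h$-striped state is $Bh^{-s}$.

\begin{thm}\label{thm:OT}
Let $m\in\{1,2\}$, $q>1$ and $s=\alpha q\in(0,1)$.
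\begin{itemize}
\item[(i)] It holds that
\[
\lim_{\epsilon\to0}\frac{\min\Fcal_\epsilon-\min\Fcal}{\epsilon^{2/(2+s)}}=\frac{2+s}{12s}\,h_*^2.
\]
\item[(ii)] Let $T_\epsilon=(X_\epsilon,u_\epsilon)\in\Tcal(\mu,\nu)$ satisfy $\Gcal_\epsilon(T_\epsilon)\leq\min\Gcal_\epsilon+o(\ell_\epsilon^2)$. Then, for every $R>0$,
\[
\lim_{\epsilon\to0}\int_Q\ \inf_{w\in\Scal_{h_*}}\int_{B_R}\big|u_\epsilon(x+\ell_\epsilon z)-w(z)\big|\dd z\dd x=0.
\]
\end{itemize}
\end{thm}

\begin{proof}
The relevant energy on states is
\[
\Ecal(P):=Y_P(0)+2^{q-1}A_{m,s}M_s(P),\qquad\text{with}\quad e(h)=\frac{h^2}{12}+2^{q-1}Bh^{-s}.
\]
Its symbol is a positive multiple of \eqref{eq:power} with $a=-2$, $b=s$ and a suitable $\gamma$. The minimum point of $e$ is $h_*$, and $e(h_*)=\frac{2+s}{12s}h_*^2$. We write $\Rcal(T)$ for the double integral in \eqref{eq:G}, and note that $\epsilon=\ell^{2+s}$.

\textit{Step 1: Upper bound.} We use a centered version of the construction in \cite[Example~4.6]{CDIS26}. Choose integers $N=N_\epsilon$ such that $h:=1/N$ satisfies $h/\ell\to h_*$. For $j=0,\dots,N$ and $x\in Q$ with $|x_1-jh|<h/2$, set
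\[
u(x):=(-1)^j,\qquad X(x):=x+(x_1-jh)e_1,
\]
where $e_1$ is the first coordinate vector. The map $X$ stretches the $j$-th stripe by a factor two onto $Q\cap\{|x_1-jh|<h\}$. These sets tile $Q$ when $j$ runs over the even indices, and also when it runs over the odd ones. Hence $T=(X,u)\in\Tcal(\mu,\nu)$, and $\int_Q|X-x|^2\dd x=h^2/12$.

The extension of $u$ belongs to $\Scal_h$, and $|u(x+z)-u(x)|$ is $h$-periodic in $x_1$. Since $|u(x)-u(x')|^q=2^{q-1}|u(x)-u(x')|$, we obtain $\Rcal(u)\leq2^{q-1}Bh^{-s}$ from \eqref{eq:pers}. The displacement $\xi:=X-\Id$ is a sawtooth function of period $h$, which satisfies $\int_Q|\xi(x+z)-\xi(x)|^q\dd x\leq Ch^q\min\{1,|z|/h\}$. Thus $\Rcal(\xi)\leq Ch^{q-s}$. Finally, $\Rcal(\Id)<+\infty$ because $q>s$. As $\Rcal^{1/q}$ is a seminorm, it follows that $\Rcal(T)\leq(1+o(1))2^{q-1}Bh^{-s}$, and so
\begin{equation}\label{eq:upper}
\limsup_{\epsilon\to0}\ell^{-2}\big(\min\Gcal_\epsilon-1\big)\leq e(h_*).
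\end{equation}

\textit{Step 2: Compactness.} Let $T_\epsilon$ be as in (ii). Let $P_\epsilon$ be the state defined by the periodic function $u_\epsilon(\ell\,\cdot)$, that is, the law of $u_\epsilon(x+\ell\,\cdot)$ with $x$ uniformly distributed in $(-1,1)^m$. We set
\[
I_\epsilon:=\ell^s\int_Q\int_Q\frac{|u_\epsilon(x)-u_\epsilon(x')|}{|x-x'|^{m+s}}\dd x\dd x'.
\]
If $v_\epsilon$ is a periodic solution of $-\Delta v_\epsilon=u_\epsilon$, then $Y_{P_\epsilon}(0)=\ell^{-2}\int_Q|\nabla v_\epsilon|^2\dd x$. Proposition~\ref{prop:cost} and the inequality $\Rcal(T_\epsilon)\geq\Rcal(u_\epsilon)$ give
\begin{equation}\label{eq:lower}
\ell^{-2}\big(\Gcal_\epsilon(T_\epsilon)-1\big)\geq Y_{P_\epsilon}(0)+2^{q-1}I_\epsilon.
\end{equation}
In particular, $I_\epsilon$ is bounded by \eqref{eq:upper}.

Reflecting a point $x'\in(-1,2)^m$ into $Q$ does not increase its distance from any $x\in Q$, and all other points $x'$ are at distance at least one from $Q$. By the symmetries of $u_\epsilon$, we therefore have
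\[
\int_{\R^m}\frac{1-C_{P_\epsilon}(z)}{|z|^{m+s}}\dd z=\ell^s\int_Q\int_{\R^m}\frac{|u_\epsilon(x)-u_\epsilon(x')|}{|x-x'|^{m+s}}\dd x'\dd x\leq3^mI_\epsilon+C\ell^s.
\]
By translation invariance, the expectation of the $W^{s,1}(B_R)$ norm under $P_\epsilon$ is thus bounded in $\epsilon$ for each $R$. Since $W^{s,1}(B_R)$ embeds compactly into $L^1(B_R)$ \cite[Theorem~7.1]{DPV12}, Markov's inequality shows that the family $(P_\epsilon)_\epsilon$ is tight in $\Xcal$. Every sequence $\epsilon\to0$ has therefore a subsequence, not relabeled, along which $P_\epsilon$ converges weakly to a state $P$. Then $C_{P_\epsilon}\to C_P$ pointwise, and $S_{P_\epsilon}\to S_P$ weakly by L\'evy's continuity theorem.

\textit{Step 3: Lower bound.} The function $k\mapsto|k|^{-2}$ is nonnegative and lower semicontinuous, so $\liminf Y_{P_\epsilon}(0)\geq Y_P(0)$. Next, fix $0<\delta<L$. By the symmetries of $u_\epsilon$,
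\[
\int_{B_L\setminus B_\delta}\frac{1-C_{P_\epsilon}(z)}{|z|^{m+s}}\dd z=\int_Q\int_{B_L\setminus B_\delta}\frac{|u_\epsilon(x+\ell z)-u_\epsilon(x)|}{|z|^{m+s}}\dd z\dd x\leq I_\epsilon+C\delta^{-s}L\ell.
\]
Here the last term accounts for the points $x$ within distance $L\ell$ of $\partial Q$. We let first $\epsilon\to0$, and then $\delta\to0$ and $L\to\infty$. By \eqref{eq:pers}, this yields $\liminf I_\epsilon\geq A_{m,s}M_s(P)$. Combining this with \eqref{eq:upper}, \eqref{eq:lower} and Theorem~\ref{thm:ground}, we find along the subsequence that
\[
e(h_*)\geq\limsup_{\epsilon\to0}\frac{\Gcal_\epsilon(T_\epsilon)-1}{\ell^2}\geq\liminf_{\epsilon\to0}\frac{\Gcal_\epsilon(T_\epsilon)-1}{\ell^2}\geq\Ecal(P)\geq e(h_*).
\]
As the original sequence was arbitrary, this proves (i).

\textit{Step 4: Identification of the pattern.} The last display also shows that $P$ minimizes $\Ecal$. By Theorem~\ref{thm:ground}~(iii), $P$ is concentrated on $\Scal_{h_*}$. The function $d_R(u):=\inf_{w\in\Scal_{h_*}}\int_{B_R}|u-w|\dd z$ is bounded and continuous on $\Xcal$, and hence $\int d_R\dd P_\epsilon\to\int d_R\dd P=0$. The integral in (ii) is at most $2^m\int d_R\dd P_\epsilon$, which proves (ii).
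\end{proof}

\begin{rem}
a) Part (ii) determines the shape and the width of the pattern, but not its direction. The energy $\Ecal$ is invariant under rotations, and the direction of the approximating stripes is allowed to depend on $x$ and $\epsilon$.

b) The upper bound \eqref{eq:upper} holds in every dimension. For $m=3$, the only ingredient missing for the matching lower bound is Proposition~\ref{prop:cost}, whose proof uses the topology of the plane. We leave this case open.
\end{rem}

\end{document}
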